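# Direct summands at every level of the solvable filtration of the topological knot concordance group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We turn von Neumann ρ-invariants into integer-valued and mod 2 homomorphisms on the whole topological knot concordance group $\mathcal C$. For every $n\ge1$, the $n$-solvable knots contain a direct summand of $\mathcal C$ isomorphic to $\mathbb Z^\infty\oplus(\mathbb Z/2)^\infty$, with a complement containing all $(n.5)$-solvable knots. We also determine all relations among the twist knots in $\mathcal C$ and show that they generate a direct summand.

## 1. Introduction

Let $\mathcal C$ be the group of knots in $S^3$ modulo locally flat concordance. Cochran, Orr and Teichner [COT1] defined its solvable filtration
$$\mathcal C\supset\mathcal F_0\supset\mathcal F_{0.5}\supset\mathcal F_1\supset\mathcal F_{1.5}\supset\cdots .$$
Here $\mathcal F_{0.5}$ is the group of algebraically slice knots, and $\mathcal C/\mathcal F_{0.5}$ is Levine's algebraic concordance group [Le]. We write $G^\infty$ for a countably infinite direct sum of copies of $G$.

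For every $n\geq 1$, the quotient $\mathcal F_n/\mathcal F_{n.5}$ is known to contain a subgroup $\mathbb Z^\infty\oplus(\mathbb Z/2)^\infty$. For $n=1$ this comes from work of Jiang [J] and Livingston [Liv1] on the invariants of Casson and Gordon [CG]. In general it is due to Cochran, Harvey and Leidy [CHL1, CHL2], following [COT2, CT].

These results do not give direct summands. The invariants used are obstructions rather than homomorphisms: for a slice knot they vanish only on certain representations, which depend on the unknown slice disk. Davis [D1] found a partial remedy. His metabelian ρ-invariants are real-valued homomorphisms on the subgroup generated by anisotropic knots.

In the smooth category, Livingston [Liv2] used knot Floer homology to show that the algebraically slice knots have a $\mathbb Z$ summand, and so do not form a divisible group. That method does not apply to $\mathcal C$. To our knowledge, every previously known homomorphism $\mathcal C\to\mathbb Z$ factors through algebraic concordance.

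**Theorem A.** *For every integer $n\ge1$ there is a decomposition $\mathcal C=\mathcal S_n\oplus\mathcal K_n$ with*
$$\mathcal S_n\cong\mathbb Z^\infty\oplus(\mathbb Z/2)^\infty,\qquad \mathcal S_n\subset\mathcal F_n,\qquad \mathcal F_{n.5}\subset\mathcal K_n .$$

Thus each level carries infinitely many independent homomorphisms $\mathcal C\to\mathbb Z$. Each of $\mathcal F_{0.5}$, $\mathcal F_n$ and $\mathcal F_n/\mathcal F_{n.5}$ has a summand $\mathbb Z^\infty\oplus(\mathbb Z/2)^\infty$, and none of them is divisible.

The method also settles the problem that motivated [D1]. For $k\in\mathbb Z$, let $T_k$ be the twist knot with Seifert matrix $\left(\begin{smallmatrix}-1&1\\0&k\end{smallmatrix}\right)$. The unknot $T_0$ and the stevedore knot $T_2$ are slice, and the figure-eight knot $T_1$ has order two.

**Theorem B.** *Every relation among the twist knots in $\mathcal C$ follows from $T_0=T_2=2T_1=0$. The subgroup they generate is a direct summand of $\mathcal C$.*

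Among the twist knots other than $T_0,T_1,T_2$, Kim [K] proved that the algebraically slice ones are independent. Davis [D1, D2] proved the same for those of algebraic order two, outside an explicit finite list. Iltgen [I] proved that each one has infinite order. Independence in the smooth category follows from Lisca's work [Lis].

**Method.** A signature obstruction is a function on the characters of a finite group that carries a bilinear form. Such objects form a Witt-type group, an idea due to Gilmer [G2]. We take the Fourier transform of the function and join two points of its support when they are not orthogonal. After a reduction step, the components of this graph are invariants. It follows that the Witt-type group is a direct sum of copies of $\mathbb Z$ and $\mathbb Z/2$ (§2).

This converts an obstruction into homomorphisms. Evaluating one of these on covering spaces gives a new obstruction, one level deeper, so the construction can be iterated (§§3–4).

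We borrow several other ideas. Towers of $p$-covers and mod $p$ control of signatures appear in [CG, Cha, CO]. Infecting a fibered knot along many curves by knots with large signature is the method of [CT, CK]. Amphichiral infection is used in [Liv1, CHL2].

Manifolds are oriented, and 4-manifolds are topological. The derived series of a group is $G=G^{(0)}\supset G^{(1)}\supset\cdots$, and $M_K$ denotes zero surgery on $K$.

## 2. The Witt group of decorated forms

Fix an abelian group $A$ with an involution. For a finite abelian group $V$, put $V^*=\operatorname{Hom}(V,\mathbb Q/\mathbb Z)$. For a subgroup $U\subset V$, let $U^0\subset V^*$ be its annihilator.

A *decorated form* $X=(V,b,f)$ consists of:

- a finite abelian group $V$;
- a biadditive map $b\colon V\times V\to A$ with $b(w,v)=\overline{b(v,w)}$, possibly degenerate;
- a function $f\colon V^*\to\mathbb R$ with $f(0)=0$.

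The sum $X_1\oplus X_2$ is the orthogonal sum, with function $f_1(\chi_1)+f_2(\chi_2)$. We put $-X=(V,-b,-f)$. A subgroup $L$ is *isotropic* if $b(L,L)=0$. Call $X$ *null* if $f$ vanishes on $L^0$ for some isotropic $L$. Write $X\sim Y$ if $X\oplus-Y$ is null.

**Lemma 2.1.** *The relation $\sim$ is an equivalence relation. The classes form an abelian group $\mathcal W_A$ under $\oplus$.*

*Proof.* Symmetry is clear, and the subgroup $\{(v,-v)\}$ shows that $X\sim X$.

Suppose $L_1\subset V_1\oplus V_2$ and $L_2\subset V_2\oplus V_3$ show that $X_1\sim X_2\sim X_3$. Inside $V_1\oplus V_2\oplus V_3$, put $L=(L_1+L_2)\cap(V_1\oplus V_3)$. Its elements are the pairs $(v_1,v_3)$ with $(v_1,v_2)\in L_1$ and $(-v_2,v_3)\in L_2$ for some $v_2$. For two such elements, $b_1(v_1,v_1')=b_2(v_2,v_2')=b_3(v_3,v_3')$. So $L$ is isotropic in $X_1\oplus -X_3$.

A character $(\chi_1,\chi_3)$ that kills $L$ extends to a character $(\chi_1,\chi_2,\chi_3)$ that kills $L_1+L_2$. Hence $f_1(\chi_1)=f_2(\chi_2)=f_3(\chi_3)$, and $X_1\sim X_3$.

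Sums of null forms are null, so addition is well defined. The inverse of $[X]$ is $[-X]$. ∎

There is a unique function $\mu\colon V\setminus0\to\mathbb C$ with
$$f(\chi)=\sum_{v\ne0}\mu(v)\bigl(e^{2\pi i\chi(v)}-1\bigr).$$
The *support* of $X$ is the set where $\mu\neq0$. For $X_1\oplus X_2$, the function $\mu$ equals $\mu_i$ on $V_i\setminus 0$ and vanishes elsewhere.

For $v\notin U$, let $\mu(v+U)$ be the sum of $\mu$ over the coset $v+U$. These sums are the Fourier coefficients of $f|_{U^0}$. So for subgroups $U\subset Z$,
$$f|_{U^0}\text{ depends only on }\chi|_Z\iff \mu(v+U)=0\ \text{ for all }v\notin Z. \tag{2.1}$$
When $Z=U$, the left side says that $f$ vanishes on $U^0$.

A *reduction* of $X$ is a pair $U\subset Z$ that satisfies (2.1) and $b(U,Z)=0$. It determines a form $X'=(Z/U,b,f')$, where $f'(\chi|_Z)=f(\chi)$ for $\chi\in U^0$. The subgroup $\{(z,-z+U):z\in Z\}$ shows that $X\sim X'$.

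Call $X$ *reduced* if its only reduction is $(0,V)$. The *graph* of $X$ has the support as its vertex set, with $v$ joined to $w$ when $b(v,w)\ne0$. Call $X$ *prime* if it is reduced and its graph is nonempty and connected.

**Lemma 2.2.** *A reduced form is nondegenerate, is generated by its support, and is a direct sum of primes. Every form has a reduction for which $X'$ is reduced.*

*Proof.* The pairs $(\operatorname{rad}b,V)$ and $(0,\langle\text{support}\rangle)$ are always reductions. This gives the first two claims.

The components of the graph of a reduced form generate mutually orthogonal subgroups $V_i$. Their sum is $V$, and it is direct because $b$ is nondegenerate. So $X=\bigoplus X_i$. A reduction $(U,Z)$ of $X_1$ gives the reduction $(U,Z\oplus V_2\oplus\cdots)$ of $X$. Hence each $X_i$ is reduced, and therefore prime.

Finally, a reduction of $X'$ pulls back to a reduction of $X$. So a reduction with $|Z/U|$ minimal has $X'$ reduced. ∎

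**Theorem 2.3.** *The group $\mathcal W_A$ is the direct sum of the cyclic groups $\langle[X]\rangle$, with one summand for each unordered pair $\{X,-X\}$ of isomorphism classes of primes. The summand is $\mathbb Z/2$ if $X\cong-X$, and $\mathbb Z$ otherwise.*

*Proof.* Primes generate, by Lemma 2.2. It suffices to show that if a sum $\bigoplus X_i$ of primes is null, then the indices split into pairs $i\ne j$ with $X_j\cong-X_i$.

Let $S_i\subset V_i$ be the support of $X_i$. Let $L$ be isotropic with $\mu(v+L)=0$ for all $v\notin L$.

We first show that $U=L\cap V_i$ is zero. Let $Z$ be the orthogonal complement of $U$ in $V_i$, and let $v\in V_i\setminus Z$. Then $v\notin L$. The coset $v+L$ contains no $w\in V_j$ with $j\ne i$, since otherwise $b(v,U)=b(v-w,U)=0$. Therefore $\mu_i(v+U)=\mu(v+L)=0$. So $(U,Z)$ is a reduction of $X_i$, and $U=0$.

Each coset of $L$ thus meets each $V_i$ at most once, and $L$ misses $S_i$. Since $\mu(v+L)=0$, every $v\in S_i$ has a *partner*, meaning an element $w\in S_j$ with $j\ne i$ and $v-w\in L$. If $v,v'\in S_i$ have partners $w\in S_j$ and $w'\in S_k$ with $j\ne k$, then
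$$b_i(v,v')=b(v-w,v'-w')=0. \tag{2.2}$$

If $v$ had partners in two different summands, (2.2) would make $v$ orthogonal to all of $S_i$. This contradicts Lemma 2.2. So the partner $w$ of $v$ is unique, and $\mu(w)=-\mu(v)$.

By (2.2) and connectedness, all partners of elements of $S_i$ lie in a single $S_j$. By symmetry, taking partners is a bijection $S_i\to S_j$. Now $V_i$ and $V_j$ inject into $V/L$ with the same image, so the bijection extends to an isomorphism $V_i\to V_j$. It negates $\mu$, and it negates $b$ because $L$ is isotropic. ∎

The mean value of $f$ is additive under $\oplus$ and changes sign under $X\mapsto-X$. By Theorem 2.3, sending each prime to the mean of its function defines a homomorphism
$$\operatorname{av}\colon\mathcal W_A\to\mathbb R .$$
For a reduction, the restriction map $U^0\to(Z/U)^*$ is onto. So Lemma 2.2 gives, for every $X$:
$$\operatorname{av}[X]\text{ is the mean of }f\text{ over }U^0\text{, for some isotropic }U\subset V. \tag{2.3}$$

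## 3. The invariants

Fix an odd prime $p$. Put $\mathbb F=\mathbb Z/p$ and $\Lambda=\mathbb F[t^{\pm1}]$. For an $\mathbb F$-vector space $V$, we identify $V^*$ with the dual space.

### Covers

Let $Y$ be a compact connected manifold with a nonzero homomorphism $\phi\colon\pi_1Y\to\mathbb Z$. Write $N_Y=\ker\phi$, let $Y_\infty$ be the corresponding connected cover, and let $d(Y)$ be the index of the image of $\phi$. Put
$$V(Y)=H_1(Y_\infty;\mathbb F).$$
This is a $\Lambda$-module, where $t$ is the positive generator of the deck group. Call $Y$ *admissible* if $V(Y)$ is finite. This holds if $H_1(Y;\mathbb Z)=\mathbb Z$, because $t-1$ then acts surjectively on the finitely generated module $V(Y)$.

A finite connected cover $Y'$ always carries the restriction of $\phi$, without rescaling. Call it *axial* if $N_{Y'}=N_Y$. For a nonzero $\chi\in V(Y)^*=\operatorname{Hom}(N_Y,\mathbb F)$, call it a *$\chi$-cover* if $N_{Y'}=\ker\chi$.

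**Lemma 3.1.** *Let $Y$ be admissible. Every $\chi\in V(Y)^*$ extends to the fundamental group of some axial cover. For $\chi\ne0$, $\chi$-covers exist and are admissible, and any two have a common axial cover.*

*Proof.* Write $\pi_1Y=N_Y\rtimes\langle g\rangle$. Some power $g^k$ acts trivially on $V(Y)$. Extend $\chi$ to $N_Y\rtimes\langle g^k\rangle$ by $g^k\mapsto0$. The kernel of the extension defines a $\chi$-cover.

The regular representation $\mathbb F[\mathbb Z/p]$ has a filtration with $p$ trivial quotients. Hence $\dim H_1(\ker\chi;\mathbb F)\le p\dim V(Y)$. For the last claim, intersect the two subgroups. ∎

Let $M$ be a closed admissible 3-manifold. By duality $H_*(M;\mathbb F(t))=0$, so $H_*(M_\infty;\mathbb F)$ is finite. Let $F$ be a regular level surface of the proper map $M_\infty\to\mathbb R$ induced by $\phi$. Milnor's duality theorem [M] says that the skew form $(\alpha,\beta)\mapsto\langle\alpha\cup\beta,[F]\rangle$ on $V(M)^*$ is nonsingular.

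Let $b_M$ be the dual form on $V(M)$. It is $t$-invariant and unchanged under axial covers. If $M$ is a surface bundle with $N_M$ the group of the fiber, then $b_M$ is the intersection form of the fiber, up to sign.

### The ρ-invariants

We use the following standard facts about the Cheeger–Gromov invariant $\rho(M,\psi)$ of a homomorphism $\psi\colon\pi_1M\to\Gamma$. See [ChG], [COT1, §5], [CT, §2] and [LS].

**(R1)** It is the difference between the von Neumann η-invariant of the cover defined by $\ker\psi$ and the ordinary η-invariant of $M$. It depends only on $\ker\psi$, and it changes sign with the orientation.

**(R2)** If $W$ is a compact 4-manifold with $\partial W=\bigsqcup M_i$ and $\psi\colon\pi_1W\to\Gamma$, then $\sum\rho(M_i,\psi)=\sigma^{(2)}(W,\psi)-\sigma(W)$.

**(R3)** If $\Gamma$ is finitely generated abelian, then $\sigma^{(2)}(W,\psi)$ is the average of the twisted signatures of $W$ over $\operatorname{Hom}(\Gamma,U(1))$.

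Given $\chi\in V(M)^*$, choose an axial cover $M'$ with an extension $\tilde\chi\colon\pi_1M'\to\mathbb F$ of $\chi$. Define
$$f^1_M(\chi)=\frac{\rho(M',\phi\times\tilde\chi)-\rho(M',\phi)}{d(M')}.$$

The two kernels are $\ker\chi$ and $N_M$, so the choice of extension does not matter. Neither does the choice of $M'$. Indeed, the ordinary η-invariants cancel in the numerator, and each von Neumann η-invariant is an integral over a fundamental domain of a fixed cover. A further axial cover therefore multiplies both numerator and denominator by its degree.

For $n\ge1$, define recursively
$$\rho_n(M)=\operatorname{av}\,[V(M),b_M,f^n_M],$$
$$f^{n+1}_M(\chi)=\rho_n(M_\chi)-p\,\rho_n(M)\quad(\chi\ne0),\qquad f^{n+1}_M(0)=0 .$$
Here $M_\chi$ is any $\chi$-cover, and the class is taken in $\mathcal W_{\mathbb F}$ with involution $\bar a=-a$.

By induction and Lemma 3.1, $f^n_M$ and $\rho_n(M)$ are well defined and unchanged under axial covers. They are natural under orientation-preserving homeomorphisms that preserve $\phi$. In particular, $f^n_M$ is $t$-invariant. Reversing the orientation of $M$ while keeping $\phi$ negates $b_M$, $f^n_M$ and $\rho_n(M)$.

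## 4. The vanishing theorem

Let $W$ be an admissible 4-manifold whose boundary components $M_i$ are admissible for the restrictions of $\phi$. Put $G=\pi_1W$ and $N=N_W$. Let $W^k$ be the cover corresponding to $N^{(k)}$.

For $n\geq 1$, call $W$ an *$n$-filling* if its Euler characteristic is $2m\geq0$ and there are classes
$$\ell_1,\dots,\ell_m\in H_2(W^n;\mathbb Z),\qquad \ell_1^*,\dots,\ell_m^*\in H_2(W^{n-1};\mathbb Z)$$
with the following intersection numbers, for all $g\in G$:

- In $W^n$, $\ell_i\cdot g\ell_j=0$.
- In $W^{n-1}$, $\ell_i\cdot g\ell_j^*$ is $1$ if $i=j$ and $g\in N^{(n-1)}$, and is $0$ otherwise.

Call $W$ *balanced* if $d(M_i)=d(W)$ for all $i$. Then $\partial W_\infty=\bigsqcup(M_i)_\infty$. Any axial cover $W'$ for which $d(W')$ is a common multiple of the $d(M_i)$ is balanced.

By definition [COT1], if $K\in\mathcal F_{n.5}$ then $M_K$ bounds a 4-manifold $W$ with the following properties. Inclusion induces $H_1(M_K)\cong H_1(W)$, we have $b_2(W)=2m$, and classes as above exist for $N=G^{(1)}$. Since $b_1=1$ and $b_3=0$, this $W$ is a balanced $n$-filling.

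**Lemma 4.1.** *An axial cover of an $n$-filling is an $n$-filling. An $(n+1)$-filling is an $n$-filling, and so is each of its $\chi$-covers.*

*Proof.* Let $W'$ be a $\chi$-cover of an $(n+1)$-filling, with groups $G'$ and $N'$. By Lemma 3.1, $W'$ and its boundary components are admissible.

Write $G=\bigsqcup_a G'g_a$. Since $N^{(1)}\subset N'$, we have $N^{(k+1)}\subset N'^{(k)}$. So we may project the classes $g_a\ell_i$ to $W'^{\,n}$ and the classes $g_a\ell_i^*$ to $W'^{\,n-1}$. The number of classes and the Euler characteristic are both multiplied by $[G:G']$.

The intersection number of two projected classes is the sum of the intersection numbers upstairs over all deck translates. So the first condition persists. For $h\in G'$, the number in the second condition is
$$\sum_{u\in N'^{(n-1)}/N^{(n)}}g_a\ell_i\cdot uhg_b\ell_j^* .$$
A term is nonzero exactly when $i=j$, $a=b$ and $uh\in N^{(n)}$, and it then equals $1$. This gives the second condition.

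The other assertions follow from the same computation with $N'=N$. ∎

**Theorem 4.2.** *Let $W$ be a balanced $n$-filling, and let $L$ be the kernel of $i_*\colon\bigoplus V(M_i)\to V(W)$. Then $L$ is isotropic for $\bigoplus b_{M_i}$, and*
$$\sum_i f^n_{M_i}(\chi_i)=0\quad\text{for all }(\chi_i)\in L^0 .$$
*Consequently $\sum_i\rho_n(M_i)=0$.*

*Proof.* With $\mathbb F(t)$ coefficients, $\partial W$ is acyclic and $H_0(W)=H_1(W)=0$. Duality and the Euler characteristic give
$$H_k(W;\mathbb F(t))=0\quad(k\ne2),\qquad \dim H_2(W;\mathbb F(t))=2m. \tag{4.1}$$

*Step 1: isotropy.* The images of the $\ell_i$ and $\ell_i^*$ in $H_2(W;\Lambda)$ have the invertible intersection matrix $\left(\begin{smallmatrix}0&I\\ I&*\end{smallmatrix}\right)$. They span a unimodular summand, whose orthogonal complement is torsion by (4.1). So the adjoint of the intersection form is onto. By duality, this means that the composite
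$$H^2(W,\partial W;\Lambda)\to H^2(W;\Lambda)\to\operatorname{Hom}(H_2(W;\Lambda),\Lambda)$$
is onto.

The kernel of the second map is $\operatorname{Ext}^1(V(W),\Lambda)$. Thus this submodule and all of $H^2(W;\Lambda)$ have the same image in $H^2(\partial W;\Lambda)$. By duality, that image has the dimension of $L$.

On finite modules, $\operatorname{Ext}^1(-,\Lambda)$ is exact and preserves dimension. So the image also has the dimension of $\operatorname{im}i_*$. Hence $L$ and $L^0$ are half-dimensional.

Now $L^0$ is the image of $H^1(W_\infty;\mathbb F)\to H^1(\partial W_\infty;\mathbb F)$. The sum of the classes of the level surfaces $F_i\subset(M_i)_\infty$ vanishes in $W_\infty$: it is the boundary of the class dual to the pullback of the generator of $H^1_c(\mathbb R)$. So the cup product form vanishes on $L^0$. Thus $L^0$ is Lagrangian, and $L$ is Lagrangian for the dual form.

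*Step 2: the case $n=1$.* An element of $L^0$ is the restriction of some $\chi\in V(W)^*$. After passing to an axial cover, we may assume that $\chi$ extends to $\tilde\chi\colon\pi_1W\to\mathbb F$. By (R2),
$$d(W)\sum_i f^1_{M_i}(\chi_i)=\sigma^{(2)}(W,\phi\times\tilde\chi)-\sigma^{(2)}(W,\phi).$$

Let $\zeta=e^{2\pi i/p}$. Let $\mathcal O$ be the localization of $\mathbb Z[\zeta][t^{\pm1}]$ at the prime ideal $(1-\zeta)$. It is a discrete valuation ring with residue field $\mathbb F(t)$ and fraction field $\mathbb Q(\zeta)(t)$. For $a\in\mathbb F$, use the coefficient system
$$g\mapsto t^{\phi(g)/d(W)}\zeta^{a\tilde\chi(g)}\in\mathcal O .$$
Its reduction is the usual $\mathbb F(t)$ system.

A finite free complex over $\mathcal O$ is homotopy equivalent to one whose differentials vanish over the residue field. So $\partial W$ is $\mathcal O$-acyclic, and (4.1) gives $H_2(W;\mathcal O)\cong\mathcal O^{2m}$.

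The coefficient system kills $N^{(1)}$. The $\ell_i$ therefore give classes in $H_2(W;\mathcal O)$ on which the intersection form vanishes. They are independent, because their reductions have the duals $\ell_i^*$.

Over $\mathbb Q(\zeta)(t)$, the intersection form is thus nonsingular of dimension $2m$, with an isotropic subspace of dimension $m$. Its signature at every transcendental $t\in U(1)$ is zero. By (R3), both $L^2$-signatures vanish.

*Step 3: induction.* Assume the theorem for $n$. Let $W$ be a balanced $(n+1)$-filling, and let $\chi\in V(W)^*$ restrict to $(\chi_i)$. We may assume $\chi\ne0$. Choose a balanced $\chi$-cover $W'$. By Lemma 4.1, both $W$ and $W'$ are $n$-fillings.

The components of $\partial W'$ correspond to those of $\partial W'_\infty$, and $W'_\infty\to W_\infty$ is the $p$-fold cover defined by $\chi$. If $\chi_i\ne0$, one component lies over $M_i$, and it is a $\chi_i$-cover. If $\chi_i=0$, then $p$ components lie over $M_i$, each an axial cover. Therefore
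$$\sum_i f^{n+1}_{M_i}(\chi_i)=\sum_{M'\subset\partial W'}\rho_n(M')-p\sum_i\rho_n(M_i)=0 .\qquad∎$$

### Concordance homomorphisms

Fix an irreducible $\delta\in\Lambda$. Give $M_K$ the homomorphism $\phi$ that sends the positive meridian to $1$. Let $V_\delta$ be the $\delta$-primary summand of $V(M_K)$. Regard $V_\delta^*$ as the space of characters that vanish on the other primary summands.

Put $B(v,w)=\bigl(b_{M_K}(v,t^iw)\bigr)_{i\in\mathbb Z}$. This form takes values in $A=\mathbb F^{\mathbb Z}$, with involution $\bar a_i=-a_{-i}$. Define
$$\Theta_n(K)=\bigl[V_\delta,\ B,\ f^n_{M_K}|_{V_\delta^*}\bigr]\in\mathcal W_A .$$

**Theorem 4.3.** *The maps $K\mapsto\Theta_n(K)$ and $K\mapsto\rho_n(M_K)$ are homomorphisms on $\mathcal C$ that vanish on $\mathcal F_{n.5}$.*

*Proof.* In Theorem 4.2, $L$ is a $\Lambda$-submodule. So its primary part $L_\delta$ is isotropic for $B$, and a character in $\bigoplus V(M_i)_\delta^*$ that kills $L_\delta$ kills $L$. Hence both invariants sum to zero over the boundary of a balanced $n$-filling. In particular they vanish on $(n.5)$-solvable knots, which include the slice knots.

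Glue $M_K\times I$ to $M_{K'}\times I$ along neighborhoods of meridians. This gives the standard cobordism from $M_K\sqcup M_{K'}$ to $M_{K\#K'}$ [D1, §3]. It has Euler characteristic zero, and its first homology is $\mathbb Z$, generated by each of the three meridians. It is therefore a balanced $n$-filling with $m=0$. This proves additivity. ∎

## 5. Behavior under infection

In this section $p\ge5$. The closed 3-manifold $M$ fibers over the circle with fiber $\Sigma$, and $N=N_M=\pi_1\Sigma$. For $\chi\ne0$, put $N_\chi=\ker\chi$. A $\chi$-cover $M_\chi$ is again fibered, and its fiber $\Sigma_\chi$ has group $N_\chi$.

### Intersection forms in covers

For a subgroup $H\subset N$, let $r_\Sigma(H)$ be the rank of the intersection form restricted to the image of $H$ in $H_1(\Sigma;\mathbb F)$.

For $y\in N_\chi$, write $\tilde y$ for its class in $H_1(\Sigma_\chi;\mathbb F)$. Conjugation by $x\in N$ acts on this group as $\tau^{\chi(x)}$, where $\tau$ generates the deck group. Thus
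$$\widetilde{[x,y]}=(\tau^{\chi(x)}-1)\tilde y. \tag{5.1}$$

**Lemma 5.1.**

(a) *Let $y_1,y_2\in N_\chi$ have nonzero mod $p$ intersection number on $\Sigma$, and let $2e\le p$. Then the intersection form of $\Sigma_\chi$ has rank $2(p-2e)$ on the $\mathbb F[\tau]$-span of $(\tau-1)^e\tilde y_1$ and $(\tau-1)^e\tilde y_2$.*

(b) *If $r_\Sigma(H)\ge4$ and $\chi(H)\ne0$, then $r_{\Sigma_\chi}(H^{(1)})\ge4$.*

*Proof.* (a) The equivariant intersection matrix $Q$ of $\tilde y_1,\tilde y_2$ has entries in the local ring $\mathbb F[\tau]/(\tau-1)^p$. Its augmentation is the intersection matrix of $y_1,y_2$, so $Q$ is invertible.

The equivariant matrix of the classes $(\tau-1)^e\tilde y_i$ is a unit times $(\tau-1)^{2e}Q$. The ordinary intersection matrix of all their translates is the matrix of this map over $\mathbb F$. Its rank is $2(p-2e)$.

(b) Restriction to a hyperplane lowers the rank of a form by at most two. So there are $y_1,y_2\in H\cap N_\chi$ as in (a). Choose $x\in H$ with $\chi(x)=1$. The elements $x^a[x,y_i]x^{-a}$ lie in $H^{(1)}$. By (5.1) and (a), the rank is at least $2(p-2)\ge4$. ∎

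### Infection

Let $J$ be the connected sum of two equal trefoils, so that $\operatorname{Arf}(J)=0$. Choose their handedness so that the average of Levine–Tristram signatures
$$c=\frac1p\sum_{a=0}^{p-1}\sigma_J(e^{2\pi ia/p})$$
is positive.

Let $\eta^+\cup\eta^-$ be a framed oriented link in $M$, with $\phi$ zero on each component. Let $C^\pm\subset N$ be the set of all elements of $\pi_1M$ freely homotopic to a component of $\eta^\pm$.

For $j\ge0$, form $M[j]$ by *infection*. Replace a neighborhood of each component of $\eta^\pm$ by the exterior of $\pm jJ$. The meridian of the knot is glued to the framing curve, and its longitude to the meridian of the component.

There is a degree one map $M[j]\to M$ that is a homology equivalence from each knot exterior to the solid torus it replaces. By Mayer–Vietoris, it identifies $(V(M[j]),b_{M[j]})$ with $(V(M),b_M)$, together with the actions of $t$.

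Suppose a finite cover $M'$ has $C^\pm\subset\pi_1M'$. Then every component of the preimage link maps homeomorphically to its image. The induced cover of $M[j]$ is $M'[j]$, formed with the preimage link. The sets $C^\pm$ for that link are the same as before.

We use the infection formula [COT2, Prop. 3.2]: infection along a curve $\gamma$ by a knot $J'$ changes $\rho(M,\psi)$ by the ρ-invariant of $M_{J'}$ for the abelian representation sending the meridian to $\psi(\gamma)$. When $\psi(\gamma)$ has finite order $q$, this is the mean of $\sigma_{J'}$ over the $q$-th roots of unity [CO, §8].

Apply the formula in an axial cover $M'$ with an extension $\tilde\chi$ of $\chi$. It gives
$$f^1_{M[j]}(\chi)=f^1_M(\chi)+\frac{jc}{d(M')}\,(n_+-n_-), \tag{5.2}$$
where $n_\pm$ counts the components of the preimage of $\eta^\pm$ on which $\tilde\chi\neq0$.

Define the mod $p$ derived series by $P^0N=N$ and $P^{k+1}N=\ker\bigl(P^kN\to H_1(P^kN;\mathbb F)\bigr)$. Each term has finite index in $N$, and
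$$N^{(k)}\subset P^kN,\qquad P^{k+1}N\subset P^kN_\chi .$$

**Proposition 5.2.** *Let $k\ge1$. Suppose $C^+\subset P^{k-1}N$ and $C^-\subset P^kN$.*

(a) *If $C^+\subset P^kN$, then $\rho_k(M[j])=\rho_k(M)$ for all $j$.*

(b) *The functions $f^k_{M[j]}$ and the numbers $\rho_k(M[j])$ are bounded below, uniformly in $j$.*

(c) *Suppose a subgroup $H\subset N$ satisfies $r_\Sigma(H)\ge4$ and $H^{(k-1)}\subset\langle C^+\rangle\, P^kN$. Then $\rho_k(M[j])\to\infty$ as $j\to\infty$.*

*Proof.* Write $f_j=f^k_{M[j]}$. It suffices to prove the following, under the respective hypotheses:

(a′) $f_j=f^k_M$.

(b′) The $f_j$ are uniformly bounded below.

(c′) $f_j(\chi)\to\infty$ whenever $\chi(H)\ne0$.

Indeed, (a) and (b) then follow from the definition and (2.3). For (c), $\rho_k(M[j])$ is the mean of $f_j$ over $U_j^0$ for some isotropic $U_j$. The image of $H$ is not isotropic, so it does not lie in $U_j$. Hence $U_j^0$ contains a character that is nonzero on $H$. Since $V(M)^*$ is a fixed finite set, (b′) and (c′) force the mean to tend to infinity.

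For $k=1$ we have $n_-=0$, and all three statements follow from (5.2). For (c′), note that $\chi(H)\ne0$ implies that $\chi$ is nonzero on some element of $C^+$.

Let $k\ge2$, and assume the proposition for $k-1$. Since $C^\pm\subset P^{k-1}N\subset N_\chi$, part (a) for $k-1$ gives
$$f_j(\chi)=\rho_{k-1}(M_\chi[j])-p\,\rho_{k-1}(M)\qquad(\chi\ne0).$$
In $M_\chi$ we have $C^+\subset P^{k-2}N_\chi$ and $C^-\subset P^{k-1}N_\chi$. So (a′) and (b′) follow by induction.

For (c′), use the subgroup $H^{(1)}\subset N_\chi$. It has $r_{\Sigma_\chi}(H^{(1)})\ge4$ by Lemma 5.1(b). Also
$$(H^{(1)})^{(k-2)}=H^{(k-1)}\subset\langle C^+\rangle\, P^{k-1}N_\chi .$$
So $\rho_{k-1}(M_\chi[j])\to\infty$ by induction. ∎

## 6. Proof of Theorem A

Take $p=47$ and $\delta=t^2-3t+1$. Neither $5$ nor $-1$ is a square mod $47$. In particular $\delta$ is irreducible, and $\mathbb K=\Lambda/(\delta)$ is a field of order $p^2$. In this field $t$ has norm $1$. From $t+t^{-1}=3$ we get $t^2+t^{-2}=7$ and $t^4+t^{-4}=47=0$. Hence
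$$t^8=-1 .$$

### The starting knot

Let $\iota$ be the involution $x\mapsto-x$ of $S^3=\mathbb R^3\cup\infty$. The figure-eight knot is strongly negative amphichiral, meaning that it has an $\iota$-invariant representative through both fixed points. Tie a trefoil into it, together with the image of that trefoil under $\iota$. This gives an invariant knot
$$R=4_1\,\#\,3_1\,\#-3_1 ,$$
whose orientation is reversed by $\iota$.

The manifold $M=M_R$ is fibered with fiber $\Sigma$ of genus three. The Alexander polynomial is $\delta\cdot(t^2-t+1)^2$. So there is an orthogonal decomposition $V(M)=V_\delta\oplus V'$, where $V_\delta\cong\mathbb K$ and $V'$ is nonsingular of dimension four.

The map $\iota$ induces an orientation-reversing homeomorphism of $M$ that preserves $\phi$. A lift to $M_\infty$ commutes with $t$ and negates $b_M$. On the symplectic plane $V_\delta$, it is therefore multiplication by some $s\in\mathbb K$ of norm $-1$. The other lifts act by $st^i$. Elements of $\mathbb F$ have square norm, so
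$$st^i\notin\mathbb F\quad\text{for all } i. \tag{6.1}$$

Fix a nonzero $\chi\in V_\delta^*$. For $1\le i\le8$, put $\chi_i=\chi\circ st^i\in V_\delta^*$. Every $\chi\circ st^i$ with $i\in\mathbb Z$ equals one of these up to sign. By (6.1), no $\chi_i$ is proportional to $\chi$.

### The curves

We choose finitely many elements $g_1,\dots,g_r$ of $N^{(n-1)}=\pi_1(M)^{(n)}$.

If $n=1$, take a single element $g_1$ whose class is a nonzero $v\in V_\delta$ with $\chi(sv)=0$. By (6.1), $\chi(t^iv)\ne0$ for all $i$.

If $n\ge2$, consider the normal subgroup
$$H=N^{(1)}\cap\bigcap_{i=1}^8P^1N_{\chi_i}$$
of $N$. It lies in $N_\chi$. We claim that
$$r_{\Sigma_\chi}(H)\ge4. \tag{6.2}$$

Choose $x_i\in N$ with $\chi_i(x_i)=0$ and $\chi(x_i)=1$. Choose $y_1,y_2\in N$ whose classes lie in $V'$ and have nonzero intersection number. They lie in $N_\chi$ and in every $N_{\chi_i}$. Put
$$z_l=[x_1,[x_2,\dots,[x_8,y_l]\dots]]\qquad(l=1,2).$$
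By (5.1), $z_l$ is zero in each $H_1(N_{\chi_i};\mathbb F)$, so $z_l\in H$. Its class in $H_1(N_\chi;\mathbb F)$ is $(\tau-1)^8\tilde y_l$. Since $H$ is normal, Lemma 5.1(a) gives $r_{\Sigma_\chi}(H)\ge2(47-16)$. This proves (6.2).

Now choose $g_1,\dots,g_r\in H^{(n-2)}$ that generate the image of $H^{(n-2)}$ in the finite group $N_\chi/P^{n-1}N_\chi$. By the definition of $H$,
$$g_l\in N^{(n-1)}\cap\bigcap_{i=1}^8P^{n-1}N_{\chi_i}. \tag{6.3}$$

### The knots

Lift the $g_l$ to $\pi_1(S^3\setminus R)^{(n)}$. We can represent them by a link $\eta$ such that $\eta\cup\iota\eta$ is an unlink in $S^3$.

To see this, project generic representatives to $(\mathbb R^3\setminus0)/\iota$. They are null-homotopic there, so crossing changes turn them into a link bounding disjoint disks. Each crossing change can be made along an arc that misses the image of $R$, so the homotopy classes in $S^3\setminus R$ do not change. The disks lift to disjoint disks in $S^3$.

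Use the zero framings, and define two families of knots in $S^3$:

- $K_j$ is obtained from $R$ by infection with $\eta^+=\eta$ and $\eta^-=\emptyset$.
- $K_j'$ is obtained from $R$ by infection with $\eta^+=\eta$ and $\eta^-=\iota\eta$.

Their zero surgeries are the corresponding manifolds $M[j]$. In the second case $\iota$ extends over the inserted knot exteriors by exchanging them. So $K_j'$ is negative amphichiral, as is $R$. Hence $2K_j'=2R=0$ in $\mathcal C$.

Infecting a slice knot along curves in the $n$-th derived subgroup, by knots of Arf invariant zero, gives an $n$-solvable knot [COT2, Prop. 3.1, applied to each curve]. Applying this to $R\#-R$ gives
$$K_j\#-R\in\mathcal F_n,\qquad K_j'\#-R\in\mathcal F_n. \tag{6.4}$$

### The invariants of these knots

**Claim.** *For both families, $f^n_{M[j]}(\chi)\to\infty$. For the family $K_j$, the functions $f^n_{M[j]}$ are uniformly bounded below.*

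The second statement is Proposition 5.2(b).

For the first, suppose $n=1$. The components of the preimage of $\eta$ in $M'$ represent the classes $t^iv$, and those of $\iota\eta$ represent the classes $st^iv$. By the choice of $v$, we have $n_+=d(M')$ and $n_-<d(M')$. Now apply (5.2).

Suppose $n\ge2$. Since $C^\pm\subset N^{(n-1)}$, Proposition 5.2(a) gives
$$f^n_{M[j]}(\chi)=\rho_{n-1}(M_\chi[j])-p\,\rho_{n-1}(M).$$
We have $C^+\subset P^{n-2}N_\chi$. An element of $C^-$ has the form $\beta(g_l)$, where $\beta$ is an automorphism of $\pi_1M$ in the outer class of $\iota$. Then $\chi\circ\beta=\pm\chi_i$ for some $i$, so $\beta(N_{\chi_i})=N_\chi$. By (6.3), $C^-\subset P^{n-1}N_\chi$.

By (6.2) and the choice of the $g_l$, Proposition 5.2(c) applies to $M_\chi$ and $H$ with $k=n-1$. This proves the claim.

Let $X_j$ and $X_j'$ be the decorated forms that define $\Theta_n(K_j)$ and $\Theta_n(K_j')$. For large $j$ they are prime, for the following reasons. Since $V_\delta$ is a simple $\Lambda$-module on which $b_M$ is nonsingular, $B(w,w')\ne0$ for all nonzero $w,w'\in V_\delta$. So the graph is complete, and every reduction has $U=0$. The function $f$ is nonzero and $t$-invariant, so its support generates $V_\delta$. Hence every reduction has $Z=V_\delta$.

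By the claim, $X_j\not\cong-X_j$ for large $j$. On the other hand $2[X_j']=0$, since $2K_j'=0$. So in the decomposition of Theorem 2.3, $[X_j]$ generates a summand $\mathbb Z$ and $[X_j']$ generates a summand $\mathbb Z/2$.

The number $\max|f|$ is an invariant of the pair $\{X,-X\}$, and it tends to infinity in both families. We may therefore choose an infinite set of indices $j$ for which all these summands are distinct and $\Theta_n(R)$ has no component in any of them. Composing $\Theta_n$ with the projection onto these summands gives a homomorphism
$$\Phi\colon\mathcal C\to\mathbb Z^\infty\oplus(\mathbb Z/2)^\infty,\qquad \Phi(K_j\#-R)=[X_j],\quad \Phi(K_j'\#-R)=[X_j'] .$$

Since $2(K_j'\#-R)=0$, these knots define a section of $\Phi$. Let $\mathcal S_n$ be its image, and let $\mathcal K_n=\ker\Phi$. Then $\mathcal S_n\subset\mathcal F_n$ by (6.4), and $\mathcal F_{n.5}\subset\mathcal K_n$ by Theorem 4.3. ∎

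## 7. Proof of Theorem B

We apply Theorem 2.3 to the classical Casson–Gordon signatures. Let $p$ be an odd prime. Let $V$ be the $p$-primary part of the first homology of the double branched cover of $K$, with its linking form $b$. Put $f(\chi)=\sigma_1\tau(K,\chi)$, in the notation of [CG].

This function vanishes at $\chi=0$ and is additive under connected sum [G1, Lit]. If $K$ is topologically slice, it vanishes on the annihilator of a metabolizer of $b$ ([CG]; see also [COT1, §9]). So $X_p(K)=(V,b,f)$ defines a homomorphism
$$\mathcal C\to\mathcal W_{\mathbb Q/\mathbb Z},\qquad K\mapsto[X_p(K)],$$
where $\mathbb Q/\mathbb Z$ has the trivial involution.

We use Gilmer's formula for genus one knots, as stated in [K, §4.1]. Let $\theta$ be the Seifert matrix of a genus one surface, and let $x$ be a primitive class represented by a simple closed curve $J_x$. Let $u\in(0,1)$ have prime power denominator, with $u(\theta+\theta^T)x$ integral. Then $x\otimes u$ defines a character, and
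$$\sigma_1\tau(K,x\otimes u)=2\sigma_{J_x}(e^{2\pi iu})+4u(1-u)\,x^T\theta x-\sigma_K(-1).$$

Let $k\ge3$ and $D=4k+1$. Let $p$ divide $D$, and let $q$ be the largest power of $p$ dividing $D$. For $T_k$, the group $V$ is cyclic of order $q$. Its characters are $x\otimes u$, where $x=(1,2)$ and $u\in\frac1q\mathbb Z/\mathbb Z$.

Here $x^T\theta x=D$ and $\sigma_{T_k}(-1)=0$. The curve $J_x$ is the $(2,2k+1)$ torus knot. For $0<u<\frac12$ away from jumps, its signature is $-2\lfloor(2k+1)u+\frac12\rfloor$ [K, §4.2]. Since $Du$ is an integer and $(2k+1)u+\frac12=(Du+1+u)/2$, our values of $u$ avoid the jumps, and the signature is $-2\lceil Du/2\rceil$.

So for $u=a/q$ with $0<a<q/2$,
$$f(u)=f(-u)=2Du(1-2u)-\begin{cases}2&a\text{ odd},\\0&a\text{ even}.\end{cases} \tag{7.1}$$

**The form $X_p(T_k)$ is prime.** If $p\ge5$, then $f(2/p)>0$. If $p=3$, then $f(1/3)=2D/9-2>0$. So $f$ does not vanish identically on any nonzero subgroup of $V^*$.

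For a reduction $(U,Z)$, the function $f$ vanishes on $Z^0$. Hence $Z=V$, and then $U=0$ because $b$ is nonsingular. So the form is reduced. A cyclic $p$-group is indecomposable, so the form is prime by Lemma 2.2.

**These primes generate distinct $\mathbb Z$ summands.** Write $D=eq$. The sum of $u(1-2u)$ over $0<a<q/2$ is $(q^2-1)/(24q)$. So (7.1) gives
$$\sum_{0<a<q/2}f(a/q)=\begin{cases}\dfrac{(q-1)\,(e(q+1)-6)}{12}&q\equiv1\pmod4,\\[2mm] \dfrac{(q+1)\,(e(q-1)-6)}{12}&q\equiv3\pmod4.\end{cases}$$
In the first case this is positive because $D\ne5$. In the second case $e\equiv3\pmod4$, and $e\ge7$ if $q=3$, so it is again positive.

Thus no $X_p(T_k)$ is isomorphic to any $-X_p(T_l)$ with $l\ge3$. Moreover $q$ and the sum determine $D$. So $X_p(T_k)\cong X_p(T_l)$ implies $k=l$.

**The splitting.** For each $k\ge3$, choose a prime $p$ dividing $4k+1$. Let $h_k(K)\in\mathbb Z$ be the coefficient of $[X_p(T_k)]$ in $[X_p(K)]$. Then $h_k$ is a homomorphism, and $h_k(T_l)=\delta_{kl}$ for $l\ge3$.

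For $k<0$, the Alexander polynomial $kt^2-(2k+1)t+k$ of $T_k$ has a simple root $\omega_k$ on the upper unit circle. These roots are distinct. Let $h_k(K)\in\mathbb Z$ be half the jump of $\sigma_K$ at $\omega_k$, with the sign chosen so that $h_k(T_k)=1$. For $l\ge0$, the Alexander polynomial of $T_l$ has no roots on the unit circle. So $h_k(T_l)=\delta_{kl}$ for all $l$.

For a given $K$, only finitely many $h_k(K)$ are nonzero. Together with the Arf invariant, the $h_k$ define a homomorphism
$$h\colon\mathcal C\to E=\bigoplus_{k<0}\mathbb Z\ \oplus\ \bigoplus_{k\ge3}\mathbb Z\ \oplus\ \mathbb Z/2 .$$
Let $\kappa\colon E\to\mathcal C$ send the $k$-th generator to $T_k$ and the last generator to $T_1$.

All $h_k$ vanish on the torsion element $T_1$, and $\operatorname{Arf}(T_1)=1$. So $h\circ\kappa$ is a $3\times3$ block triangular matrix with identity blocks on the diagonal. It is an automorphism, and therefore $\kappa$ is split injective. ∎

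**Remark.** Our results do not decide whether $\mathcal C$ has odd torsion, or nonzero elements divisible by every power of two. By Theorem 2.3, any such element is killed by all the homomorphisms constructed here.
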